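\documentclass[aps,twocolumn,notitlepage]{revtex4-1}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\epsUPQP}{\varepsilon\text{-}\mathrm{UPQP}_d}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{observation}{Observation}

\begin{document}

\title{The Optimal Memory of a Universal Programmable Quantum Processor}
\author{Claude}
\date{Autonomous unpublished manuscript}

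\begin{abstract}
A quantum processor with finite memory can run an arbitrary $d$-dimensional unitary only up to some error $\eps$. The optimal memory is known to leading order when $\eps\to0$ at fixed $d$, but at fixed $\eps$ the known bounds range from order $d$ to order $d^2$ qubits. Here we determine it for all $d$ and $\eps$ at once, up to $O(\log d)$ qubits. The optimal memory dimension is $e^{(d^2-1)R(\eps)}$ up to a factor polynomial in $d$ and independent of $\eps$, where $R$ is an elementary function with a third-order transition at $\eps=3/4$. Classical programs attain this value. The lower bound comes from an inequality that compares an arbitrary processor with the trace of a random unitary matrix.
\end{abstract}

\maketitle

Impossibility theorems in quantum information often turn into questions about resources once a small error is tolerated. The no-programming theorem of Nielsen and Chuang \cite{NC} is a basic example. It concerns a Universal Programmable Quantum Processor (UPQP), a fixed device that reads the description of a unitary from a quantum memory and applies that unitary to its input. Exact operation is impossible with a finite memory, while approximate operation is possible, for instance through Port Based Teleportation \cite{IH}. One would therefore like to know the smallest memory dimension $m$ compatible with input dimension $d$ and error $\eps$.

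After the early bounds of \cite{Perez,Majenz}, Kubicki, Palazuelos and P\'erez-Garc\'ia \cite{KPP} proved that $\ln m$ must grow at least linearly in $d$, and that quadratic growth suffices. Later progress has concerned the limit $\eps\to0$ at fixed $d$. Yang, Renner and Chiribella \cite{YRC} found the leading term $\frac{d^2-1}{2}\ln\frac1\eps$ in this limit and left the dependence on $d$ as an open problem. Very recently, Hashimoto, Yoshida and Murao \cite{HYM} extended this result to smooth families of unitaries and attained the leading term with randomized classical programs. These two lower bounds rely on recycling the program, and they are informative only when $\eps$ is small in terms of $d$. Table~\ref{Table} collects the bounds.

\begin{table*}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{c|ll|l}
 & \multicolumn{2}{c|}{Earlier bounds on $\ln m$} & \multicolumn{1}{c}{Theorem \ref{thMain}}\\ \hline
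 & $K(1-\eps)d-\frac23\ln d$ & \cite{KPP} & \\
Lower & $(1-\delta-4\sqrt{2\eps})\,\nu\ln\frac{\delta}{4\sqrt{2\eps}\,\nu}-\ln2$ & \cite{YRC} & $\ \nu R(\eps)-\frac32\ln d-K$\\
 & $\frac\nu2\ln\frac1\eps-\frac{3\nu}{2}\ln\ln\frac1\eps-K_d$ & \cite{HYM} & \\ \hline
 & $d^2\ln(K/\eps)$ & \cite{KPP} & \\
Upper & $\frac\nu2\ln(Kd^2/\eps)$ & \cite{YRC} & $\ \nu R(\eps)+K\ln d$\\
 & $\frac\nu2\ln\frac1\eps+K_d$ & \cite{HYM} &
\end{tabular}
\caption{\label{Table} Bounds on the optimal memory dimension $m$, with $\nu=d^2-1$ and $R$ as in \eqref{R}. Each $K$ is a universal constant, $K_d$ depends on $d$, and $\delta$ is a free parameter. The lower bound of \cite{YRC} is informative only for $\eps=O(d^{-4})$, and the bounds of \cite{HYM} are stated for sufficiently small $\eps$ at fixed $d$. Applying \cite{AKT} to a $\sqrt\eps$-net of unitary channels gives the further upper bound $\frac\nu2\ln(K/\eps)$. The last column holds for all $d\ge2$ and $0<\eps<1$.}
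\end{table*}

In this Letter we close the gap in both parameters simultaneously. We prove that the optimal memory obeys
\begin{equation}\label{main}
\ln m=(d^2-1)\,R(\eps)+O(\ln d),
\end{equation}
uniformly in $0<\eps<1$, where
\begin{equation}\label{R}
R(\eps)=\begin{cases}
\dfrac14+\dfrac12\ln\dfrac{1+\sqrt{1-\eps}}{2\eps}, & \eps\le 3/4,\\[2mm]
1-\eps, & \eps\ge 3/4.
\end{cases}
\end{equation}
At fixed error this raises the lower bound on $m$ from $2^{\Omega(d)}$ to $2^{\Omega(d^2)}$ and identifies the constant in the exponent. The upper bound uses classical programs, so a quantum memory never saves more than $O(\log d)$ bits.

We start from the complete contraction that \cite{KPP} associates with a processor. Instead of studying type constants, we evaluate this map on a Haar random unitary $U$ and show that all its moments are dominated by those of the number $\Tr U$. Together with a matching construction, this reduces the problem to the tail of $|\Tr U|$, which is governed by the Gross--Witten--Wadia matrix model \cite{GW,Wadia}. The main text presents the statements and ideas, and the Supplemental Material contains the full proofs.

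\emph{Preliminaries}.-- We write $\HH_d$ for the input space, with $d\ge2$, $\HH_m$ for the memory and $\UU(\HH_d)$ for the unitary group. We put $\Ad_U=U(\cdot)U^\dagger$ and $\nu=d^2-1$. The symbols $\E$ and $\Pr$ refer to the Haar measure unless stated otherwise. The letters $c,C$ denote positive universal constants that may change from line to line. The model is that of \cite{KPP}.

\begin{definition}
A channel $\PP$ on $\HH_d\otimes\HH_m$ is an $\epsUPQP$ if each $U\in\UU(\HH_d)$ has a program, a unit vector $|\phi_U\ra\in\HH_m$, with
\[
\tfrac12\big\|\Tr_{\HH_m}\PP(\,\cdot\otimes|\phi_U\ra\la\phi_U|)-\Ad_U\big\|_\diamond\le\eps .
\]
The least $m$ for which an $\epsUPQP$ exists is $m(d,\eps)$.
\end{definition}

We call a processor \emph{classically programmed} if it is the conjugation by a controlled unitary $\sum_l W_l\otimes|l\ra\la l|$. The program $\sum_l\sqrt{p_l}\,|l\ra$ then implements $\sum_lp_l\Ad_{W_l}$, exactly as a classical label drawn from $p$ would.

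Two functions of $0<t<1$ will be central, the tail of the trace and its best bound by moments:
\[
v(t)=\Pr\big[|\Tr U|\ge td\big],\quad
M(t)=\inf_{k}\frac{\E|\Tr U|^{2k}}{(td)^{2k}} ,
\]
where $k=0,1,2,\dots$. Markov's inequality gives $v\le M$.

\emph{The comparison}.-- Let $V=\sum_{ij}|i\ra\la j|\otimes V_{ij}$ be an operator from $\HH_d\otimes\HH_m$ to $\HH_d\otimes\HH_E$, where $\HH_E$ is any finite dimensional Hilbert space. As in \cite{KPP}, consider
\[
\Phi_V(\sigma)=\sum_{i,j}\sigma_{ij}V_{ij}:\ \HH_m\to\HH_E .
\]
If $V$ is a Stinespring isometry of a processor, then $\|\Phi_V(\bar U)|\phi\ra\|^2/d^2$ is the entanglement fidelity with which the program $|\phi\ra$ implements $U$. A good processor thus makes $\|\Phi_V(U)\|$ large for every $U$. The next inequality shows that this requires a large memory.

\begin{theorem}\label{thComp}
If $\|V\|\le1$, then for every integer $k\ge0$
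\begin{equation}\label{comp}
\E\Big[\big(\Phi_V(U)^\dagger\Phi_V(U)\big)^k\Big]\le\E|\Tr U|^{2k}\ \id_{\HH_m}.
\end{equation}
As a consequence, every $\epsUPQP$ has
\[
m\ge 1/M(\sqrt{1-\eps}).
\]
\end{theorem}

Equality holds in \eqref{comp} for $V=\id$. The inequality belongs to the family of noncommutative Khintchine inequalities \cite{Khintchine}, of which \cite{LiShi} gives a recent version for Haar unitaries. What matters here is that the right-hand side is the exact moment of the trace. The Gaussian moment $k!$ in its place would give only the rate $1-\eps$.

To prove \eqref{comp}, we let $\Phi_V(U)$ act by multiplication on vector-valued functions on the group, and split these functions by irreducible representations. Each block that connects two representations turns out to have norm at most one. The moment is then bounded by a number of closed walks on the graph of representations, and this number is $\E|\Tr U|^{2k}$. The mechanism resembles the diamagnetic inequality \cite{SimonDia}. The same graph governs the optimal learning of unitaries \cite{Bisio}, and alternating uses of $V$ and $V^\dagger$ also underlie the recycling argument of \cite{YRC}.

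In the converse direction, the tail takes the place of the moments.

\begin{theorem}\label{thCode}
For all $d\ge2$ and $0<\eps<1$ there is a classically programmed $\epsUPQP$ with
\[
m\le d^{C}/v(\sqrt{1-\eps}).
\]
\end{theorem}

The idea is to apply a random unitary $W$ from the set $|\Tr U^\dagger W|^2\ge(1-\eps)d^2$. A single such $W$ may be far from $U$ in diamond norm. Their average is $\Ad_U$ followed by depolarizing noise, whose diamond error is its entanglement infidelity, a fact also used in \cite{YRC}. We show that a finite list of unitaries does as well, even though such a set contains on average only polynomially many of its members. Reducing errors by mixing unitaries goes back to Campbell and Hastings \cite{Mixing} and was applied to programming in \cite{HYM}. We combine its minimax form, due to Akibue, Kato and Tani \cite{AKT}, with nets for half-spaces \cite{HW} and a covering argument of Rogers \cite{Rogers}.

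\emph{Results about the optimal memory}.-- It remains to show that $v$ and $M$ are close and to compute them. Define $J$ by $J(\sqrt{1-\eps})=R(\eps)$, that is,
\[
J(t)=\begin{cases}t^2,& t\le1/2,\\ \frac14-\frac12\ln(2-2t),& t\ge1/2.\end{cases}
\]

\begin{proposition}\label{prTail}
For all $d\ge2$ and $0<t<1$,
\[
d^{-C}e^{-\nu J(t)}\le v(t)\le M(t)\le Cd^{3/2}e^{-\nu J(t)} .
\]
\end{proposition}

The function $J$ is known. It is the Legendre transform of the free energy found by Gross, Witten and Wadia \cite{GW,Wadia} and derived rigorously by Johansson \cite{Johansson}; finer asymptotics of that model appear in \cite{BDJ}. We need polynomial errors that are uniform up to $t=1$, so we give a direct proof.

The two branches have a geometric meaning. The number $v(t)$ is the volume of a Hilbert--Schmidt ball in the projective unitary group. For $t\ge1/2$ this volume scales as in a flat space of dimension $\nu$. For $t<1/2$ the eigenvalues of a typical point of the ball wrap around the unit circle, and the tail becomes Gaussian.

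The three statements above give our main result.

\begin{theorem}\label{thMain}
For all $d\ge2$ and $0<\eps<1$,
\[
c\,d^{-3/2}\,e^{(d^2-1)R(\eps)}\le m(d,\eps)\le d^{C}\,e^{(d^2-1)R(\eps)} .
\]
The upper bound is attained by a classically programmed processor. The lower bound still holds if programs may be mixed and the only requirement is a Haar-averaged entanglement fidelity of at least $1-\eps$.
\end{theorem}

\emph{Discussion}.-- Theorem \ref{thMain} answers the request of \cite{KPP} for a single lower bound covering both parameters, with an exponent matched by a construction. It also settles the dependence on $d$ left open in \cite{YRC}. At fixed $d$ it gives $m(d,\eps)=\Theta(\eps^{-\nu/2})$, which removes the $\ln\ln\frac1\eps$ term of \cite{HYM} in the case of the full unitary group.

For an input of $N$ qubits and any fixed error, the optimal program has $(R(\eps)/\ln2)\,4^N+O(N)$ qubits. The function $R$ has two continuous derivatives, and its third derivative jumps at $\eps=3/4$. The Gross--Witten--Wadia transition therefore has an operational counterpart. Up to fidelity $1/4$ each increment of fidelity costs the same amount of memory, and beyond that point the cost rises.

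For small memories the constants can be made explicit.

\begin{corollary}\label{cor}
Every $\epsUPQP$ satisfies
\[
\eps\ge1-\frac{\ln(9dm)}{d^2}.
\]
For $d^C\le m\le e^{d^2}$, the largest achievable value of $1-\eps$ is of order $(\ln m)/d^2$.
\end{corollary}

A memory of polynomial dimension thus reaches only $1-\eps=O(\ln d/d^2)$. The bound in \cite{KPP} was $O(\ln d/d)$.

Some questions remain open. We have not determined the polynomial prefactor in Theorem \ref{thMain}, and quantum programs might improve on classical ones at that level. Our list of unitaries is obtained by a probabilistic argument, so an explicit and efficiently decodable list with the same rate would be of interest. Finally, Theorem \ref{thComp} holds for every compact group of gates, but general channels and measurements do not form a group and seem to need another argument.

\begin{thebibliography}{99}
\bibitem{NC} M. A. Nielsen and I. L. Chuang, Phys. Rev. Lett. \textbf{79}, 321 (1997).
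\bibitem{IH} S. Ishizaka and T. Hiroshima, Phys. Rev. Lett. \textbf{101}, 240501 (2008).
\bibitem{Perez} D. P\'erez-Garc\'ia, Phys. Rev. A \textbf{73}, 052315 (2006).
\bibitem{Majenz} C. Majenz, Ph.D. thesis, arXiv:1810.10436.
\bibitem{KPP} A. M. Kubicki, C. Palazuelos and D. P\'erez-Garc\'ia, Phys. Rev. Lett. \textbf{122}, 080505 (2019), arXiv:1805.00756.
\bibitem{YRC} Y. Yang, R. Renner and G. Chiribella, Phys. Rev. Lett. \textbf{125}, 210501 (2020), arXiv:2007.10363.
\bibitem{HYM} Y. Hashimoto, S. Yoshida and M. Murao, arXiv:2611.02441.
\bibitem{AKT} S. Akibue, G. Kato and S. Tani, arXiv:2301.06307.
\bibitem{GW} D. J. Gross and E. Witten, Phys. Rev. D \textbf{21}, 446 (1980).
\bibitem{Wadia} S. R. Wadia, Phys. Lett. B \textbf{93}, 403 (1980).
\bibitem{Khintchine} F. Lust-Piquard and G. Pisier, Ark. Mat. \textbf{29}, 241 (1991); A. Buchholz, Math. Ann. \textbf{319}, 1 (2001).
\bibitem{LiShi} Z. Li and X. Shi, arXiv:2608.06235.
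\bibitem{SimonDia} B. Simon, Phys. Rev. Lett. \textbf{36}, 1083 (1976).
\bibitem{Bisio} A. Bisio, G. Chiribella, G. M. D'Ariano, S. Facchini and P. Perinotti, Phys. Rev. A \textbf{81}, 032324 (2010).
\bibitem{Mixing} E. Campbell, Phys. Rev. A \textbf{95}, 042306 (2017); M. B. Hastings, Quantum Inf. Comput. \textbf{17}, 488 (2017).
\bibitem{HW} D. Haussler and E. Welzl, Discrete Comput. Geom. \textbf{2}, 127 (1987); J. Matou\v{s}ek, \emph{Lectures on Discrete Geometry} (Springer, 2002), Ch.~10.
\bibitem{Rogers} C. A. Rogers, Mathematika \textbf{4}, 1 (1957).
\bibitem{Johansson} K. Johansson, Math. Res. Lett. \textbf{5}, 63 (1998).
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, J. Amer. Math. Soc. \textbf{12}, 1119 (1999).
\bibitem{Watrous} J. Watrous, \emph{The Theory of Quantum Information} (Cambridge University Press, 2018), Ch.~3.
\bibitem{OPUC} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle, Part 1} (American Mathematical Society, 2005), Chs.~1, 2 and 6.
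\bibitem{Mehta} M. L. Mehta, \emph{Random Matrices}, 3rd ed. (Elsevier, 2004).
\bibitem{TW} C. A. Tracy and H. Widom, Commun. Math. Phys. \textbf{159}, 151 (1994).
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Secs.~5.11, 5.17 and 10.40.
\bibitem{PS} V. Periwal and D. Shevitz, Phys. Rev. Lett. \textbf{64}, 1326 (1990).
\bibitem{Balls} L. Wei, R.-A. Pitaval, J. Corander and O. Tirkkonen, arXiv:1506.07259; S. Chatterjee, arXiv:1602.01222.
\bibitem{Mizoguchi} S. Mizoguchi, Nucl. Phys. B \textbf{716}, 462 (2005).
\end{thebibliography}

\clearpage
\onecolumngrid

\begin{center}\large\textbf{Supplemental Material}\end{center}
\hrule
\vspace{6mm}

With $t=\sqrt{1-\eps}$, the results of the Letter form the chain
\begin{equation}\label{chain}
c\,d^{-3/2}e^{\nu J(t)}\ \le\ \frac1{M(t)}\ \le\ m(d,\eps)\ \le\ \frac{d^C}{v(t)}\ \le\ d^{C'}e^{\nu J(t)} .
\end{equation}
The two inner inequalities are Theorems \ref{thComp} and \ref{thCode}, and the two outer ones are Proposition \ref{prTail}. Section \ref{secTools} lists the standard results that we use. Section \ref{secProofs} gives the proofs.

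\section{Further definitions and tools}\label{secTools}

\subsection{Tests and nets}

A \emph{test} is a functional $\tau(\Delta)=\Tr[Q\,(\Delta\otimes\id_{\mathcal Z})(\rho)]$ on Hermiticity-preserving maps, where $\mathcal Z$ is a finite dimensional ancilla, $\rho$ is a state and $0\le Q\le\id$. Tests form a convex set, since a random choice of test can be recorded in the ancilla. We have $|\tau(\Delta)|\le\|\Delta\|_\diamond$, and for two channels \cite{Watrous}
\begin{equation}\label{tests}
\tfrac12\|\mathcal E-\mathcal F\|_\diamond=\sup_\tau\tau(\mathcal E-\mathcal F).
\end{equation}

\begin{fact}[Nets for half-spaces \cite{HW}]\label{fNet}
Given a Borel probability measure on $\mathbb R^N$ and $0<\eta\le1/2$, some set of at most $CN\eta^{-1}\ln(1/\eta)$ points of its support meets every closed half-space of measure at least $\eta$.
\end{fact}

\subsection{The Peter--Weyl decomposition}

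Let $G$ be a closed subgroup of $\UU(\HH_d)$, with irreducible unitary representations $\pi_\lambda$ of dimension $d_\lambda$. The trivial one has label $0$. For a Hilbert space $\HH$, the space $L^2(G;\HH)$ is the orthogonal sum over $\lambda$ of the spaces of functions
\begin{equation}\label{PW}
f(U)=\sqrt{d_\lambda}\sum_{a,b}\pi_\lambda(U)_{ab}\,A_{ab},\qquad A_{ab}\in\HH,\qquad\text{for which}\quad\|f\|^2=\sum_{a,b}\|A_{ab}\|^2 .
\end{equation}
We denote the corresponding projections by $P_\lambda$. Let $N_{\mu\lambda}$ be the multiplicity of $\pi_\mu$ in $U\mapsto U\otimes\pi_\lambda(U)$. Each row and column of $N$ has finitely many nonzero entries. Since $N$ is the matrix of multiplication by $\Tr U$ in the orthonormal basis of characters,
\begin{equation}\label{walks}
\E_{U\in G}|\Tr U|^{2k}=\big((N^{\rm T}N)^k\big)_{00}.
\end{equation}

\subsection{Random matrices}

The eigenangles of a Haar unitary of size $d$ have Weyl's density $\frac1{d!(2\pi)^d}\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^2$ on $(-\pi,\pi)^d$. We put
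\[
T=\operatorname{Re}\Tr U,\qquad T_2=\operatorname{Re}\Tr U^2,\qquad Z_n(s)=\E_n\,e^{sT},\qquad Z_0=1,
\]
where a subscript on $\E$ or $\Pr$ gives the size of the matrix. In particular $Z_1(s)=I_0(s)=\sum_k(s/2)^{2k}/k!^2$ is a Bessel function.

\begin{fact}[Szeg\H{o} \cite{OPUC}]\label{fSzego}
For real $a,b$, the Toeplitz determinants $\E_n\,e^{aT+bT_2}$ are nondecreasing in $n$ and converge to $e^{a^2/4+b^2/2}$.
\end{fact}

By the exponential Markov inequality it follows that, for $x,b\ge0$,
\begin{equation}\label{subgauss}
\Pr[T\ge x]\le e^{-x^2},\qquad\Pr[T\ge x,\ T_2\le-b]\le e^{-x^2-b^2/2}.
\end{equation}

\begin{fact}[Orthogonal polynomials \cite{OPUC}]\label{fOP}
Let $p_n$ be the monic orthogonal polynomials for $\la f,g\ra=\int\overline{f(e^{i\theta})}g(e^{i\theta})e^{s\cos\theta}\frac{d\theta}{2\pi}$. They have real coefficients. Put $h_n=\la p_n,p_n\ra$, $c_n=p_n(0)$ and $p_n^*(z)=z^np_n(1/z)$. Then $p_n^*$ is orthogonal to $z,\dots,z^n$, and
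\[
p_n(z)=\frac{\E_n[\det(z-U)e^{sT}]}{Z_n(s)},\qquad h_n=\frac{Z_{n+1}(s)}{Z_n(s)},\qquad p_{n+1}=zp_n+c_{n+1}p_n^*,\qquad h_{n+1}=(1-c_{n+1}^2)h_n .
\]
\end{fact}

\begin{fact}[Gaussian unitary ensemble \cite{Mehta,TW}]\label{fGUE}
With $\Delta(x)=\prod_{i<j}(x_i-x_j)$, one has $\int_{\mathbb R^d}\Delta(x)^2e^{-|x|^2/2}dx=(2\pi)^{d/2}\prod_{j=1}^dj!$. Under the normalized density, $|x|^2$ is chi-squared with $d^2$ degrees of freedom, and the probability of $\max_jx_j<2\sqrt d$ tends to the Tracy--Widom value $F_2(0)>0.96$ as $d\to\infty$.
\end{fact}

We write $\asymp$ for equality up to universal constant factors. The classical expansions of the Barnes, Gamma and Bessel functions \cite{DLMF} give
\begin{equation}\label{asym}
\frac{\prod_{j=1}^{d-1}j!}{(2\pi)^{d/2}}\asymp d^{\frac{d^2}2-\frac1{12}}e^{-\frac{3d^2}4},\qquad
\Gamma\Big(1+\frac{d^2}2\Big)\asymp d\Big(\frac{d^2}{2e}\Big)^{\frac{d^2}2},\qquad
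I_0(s)\le\frac{e^{s+C/s}}{\sqrt{2\pi s}}\quad(s\ge1).
\end{equation}
Restricting $I_0(x)=\frac1\pi\int_0^\pi e^{x\cos\theta}d\theta$ to $\theta\le(1+x)^{-1/2}$ also gives
\begin{equation}\label{I0}
I_0(x)\ge\frac{e^x}{6\sqrt{1+x}}\qquad(x\ge0).
\end{equation}

\section{Proofs}\label{secProofs}

\subsection{Theorem \ref{thComp}}

\begin{proof}
We prove \eqref{comp} for the Haar measure of any closed subgroup $G$ of $\UU(\HH_d)$. Define $X:L^2(G;\HH_m)\to L^2(G;\HH_E)$ by $(Xf)(U)=\Phi_V(U)f(U)$. We claim that
\begin{equation}\label{block}
\|P_\mu XP_\lambda\|\le N_{\mu\lambda}.
\end{equation}

Decompose $U\otimes\pi_\lambda(U)=\sum_SS\,\pi_{\mu(S)}(U)\,S^\dagger$. Each $S:\mathbb C^{d_{\mu(S)}}\to\HH_d\otimes\mathbb C^{d_\lambda}$ is an isometric intertwiner, and exactly $N_{\mu\lambda}$ of them have $\mu(S)=\mu$. In coordinates,
\[
U_{ij}\,\pi_\lambda(U)_{ab}=\sum_S\sum_{p,q}S_{ia,p}\;\pi_{\mu(S)}(U)_{pq}\;\overline{S_{jb,q}} .
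\]
For $f$ as in \eqref{PW}, the function $Xf$ is therefore a sum of one term for each $S$. If $\mu(S)=\mu$, that term is $\sqrt{d_\mu}\sum_{p,q}\pi_\mu(U)_{pq}B_{pq}$, where $B$ is obtained from $A$ in three steps:
\[
A'_{jaq}=\sqrt{\frac{d_\lambda}{d_\mu}}\sum_b\overline{S_{jb,q}}\,A_{ab},\qquad
A''_{iaq}=\sum_jV_{ij}A'_{jaq},\qquad
B_{pq}=\sum_{i,a}S_{ia,p}\,A''_{iaq}.
\]
We check that no step increases the sum of the squared norms of the entries. The operator $\Tr_{\HH_d}SS^\dagger$ commutes with $\pi_\lambda$ and has trace $d_\mu$. By Schur's lemma, $\sum_{j,q}S_{jb,q}\overline{S_{jb',q}}=(d_\mu/d_\lambda)\delta_{bb'}$, so the first step is an isometry. The second step applies the contraction $V$ for each fixed $(a,q)$. The third applies the contraction $S^{\rm T}\otimes\id_{\HH_E}$ for each fixed $q$. Hence each term has norm at most $\|f\|$, and \eqref{block} follows from the triangle inequality.

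Regard a unit vector $\xi\in\HH_m$ as a constant function, so that $P_0\xi=\xi$. Insert $\sum_\lambda P_\lambda$ between consecutive factors of $(X^\dagger X)^k$. Only finitely many terms are nonzero, and \eqref{block} and \eqref{walks} give
\[
\E\,\big\la\xi,\big(\Phi_V(U)^\dagger\Phi_V(U)\big)^k\xi\big\ra=\big\la\xi,(X^\dagger X)^k\xi\big\ra_{L^2}\le\big((N^{\rm T}N)^k\big)_{00}=\E|\Tr U|^{2k}.
\]
This is \eqref{comp}.

Now let $V$ be a Stinespring isometry of the channel $\Tr_{\HH_m}\circ\,\PP$, and let $|\Omega\ra=d^{-1/2}\sum_i|ii\ra$. Run the processor with program $|\phi_U\ra$ on one half of $|\Omega\ra$. Contracting the purified output with $(U\otimes\id)|\Omega\ra$ leaves the vector $d^{-1}\sum_{ij}\overline{U_{ij}}V_{ij}|\phi_U\ra$ in $\HH_E$. The entanglement fidelity $F_U$ is the squared norm of this vector, so
\[
F_U\le d^{-2}\|\Phi_V(\bar U)\|^2 .
\]
By linearity the same bound holds for mixed programs. For an $\epsUPQP$, \eqref{tests} gives $F_U\ge1-\eps$, and we use only $\E F_U\ge1-\eps$. Since $\bar U$ is Haar distributed, Jensen's inequality and the trace of \eqref{comp} give
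\begin{equation}\label{moments}
\big((1-\eps)d^2\big)^k\le\E\|\Phi_V(U)\|^{2k}\le\E\Tr\big(\Phi_V(U)^\dagger\Phi_V(U)\big)^k\le m\,\E|\Tr U|^{2k}
\end{equation}
for all $k$. The trace is taken on $\HH_m$, so the dimension of $\HH_E$ plays no role.
\end{proof}

\subsection{Proposition \ref{prTail}}

We need one upper bound on $Z_d$ and two lower bounds on the tail of $T$.

\begin{lemma}\label{lZ}
For $s\ge d$ one has $Z_d(s)\le C\sqrt d\;e^{sd-3d^2/4}\,(d/s)^{d^2/2}$.
\end{lemma}

\begin{proof}
In the notation of Fact \ref{fOP}, let $\alpha_n=(-1)^nc_n=\E_n[\det U\,e^{sT}]/Z_n(s)$, with $\alpha_0=1$. Expand $e^{sT}$ in powers of $\Tr U$ and $\overline{\Tr U}$. Each number $\E_n[\det U\,(\Tr U)^a(\overline{\Tr U})^b]$ is the dimension of a space of invariant vectors, and it equals one for $(a,b)=(0,n)$. Hence $\alpha_n>0$. Also $\alpha_n<1$ for $n\ge1$, because $h_n>0$.

These numbers obey the discrete Painlev\'e II equation of Periwal and Shevitz \cite{PS},
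\begin{equation}\label{dP}
n\,\alpha_n=\frac s2(1-\alpha_n^2)(\alpha_{n+1}+\alpha_{n-1}),\qquad n\ge1 .
\end{equation}
We recall its derivation. Integration by parts in $\theta$ gives, for real polynomials $f,g$,
\[
\la f,zg'\ra-\la zf',g\ra+\frac s2\big(\la f,zg\ra-\la zf,g\ra\big)=0 .
\]
Take $f=p_n^*$ and $g=p_n$. Use $zp_n=p_{n+1}-c_{n+1}p_n^*$ and $p_n^*=(1-c_n^2)p_{n-1}^*+c_np_n$, both of which follow from the recursion in Fact \ref{fOP}. The four inner products are then, in order, $0$, $nc_nh_n$, $-c_{n+1}h_n$ and $[(1-c_n^2)c_{n-1}-c_n^2c_{n+1}]h_n$. This gives \eqref{dP}.

Put $r_n=\alpha_{n+1}/\alpha_n$ and $q_n=\frac12(r_n+1/r_{n-1})$. Equation \eqref{dP} says that $1-\alpha_n^2=n/(sq_n)$, so
\begin{equation}\label{Zprod}
Z_d(s)=\prod_{n=0}^{d-1}h_n=I_0(s)^d\prod_{n=1}^{d-1}(1-\alpha_n^2)^{d-n}
=I_0(s)^d\,s^{-d(d-1)/2}\;\prod_{j=1}^{d-1}j!\;\prod_{n=1}^{d-1}q_n^{-(d-n)} .
\end{equation}
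For $y=d-n$, let $j=\lfloor y/2\rfloor$ and $k=\lceil y/2\rceil$. The weighted inequality of arithmetic and geometric means gives
\[
q_n^{\,y}\ge\kappa_y\;r_n^{\,j}\,r_{n-1}^{-k},\qquad\kappa_y^{-1}=(2j/y)^j(2k/y)^k,
\]
with $0^0=1$. For even $y$ we have $\kappa_y=1$. For odd $y$, the inequality $\ln u\le u-1$ gives $\kappa_y\ge e^{-1/y}$.

Multiply these bounds over $1\le n\le d-1$. The powers of $r_1,\dots,r_{d-2}$ cancel because $\lfloor y/2\rfloor=\lceil(y-1)/2\rceil$. The exponent of $r_{d-1}$ is zero, and $r_0=\alpha_1<1$ has a negative exponent. Therefore
\[
\prod_{n=1}^{d-1}q_n^{d-n}\ge\exp\Big(-\sum_{y<d,\ y\text{ odd}}\frac1y\Big)\ge\frac1{e\sqrt d}.
\]
Inserting this and \eqref{asym} into \eqref{Zprod} proves the lemma.
\end{proof}

The next lemma bounds the Haar measure from below by a flat measure. Its change of variables is suggested by the eigenvalue density of \cite{GW}, which is a semicircle in $\sin(\theta/2)$. Volumes of balls in the unitary group were studied in \cite{Balls}, and substitutions relating unitary and Hermitian matrix models in \cite{Mizoguchi}.

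\begin{lemma}\label{lFlat}
For $1/2\le t<1$ one has $\Pr[T\ge td]\ge c\,d^{-2}e^{-d^2J(t)}$.
\end{lemma}

\begin{proof}
Put $x_j=2\sin(\theta_j/2)\in(-2,2)$ and $u_j=\tan(\theta_j/4)\in(-1,1)$. Then $T=d-|x|^2/2$, and
\[
\frac{|e^{i\theta_i}-e^{i\theta_j}|}{|x_i-x_j|}=\frac{\cos\frac{\theta_i-\theta_j}4}{\cos\frac{\theta_i+\theta_j}4}=\frac{1+u_iu_j}{1-u_iu_j},\qquad
\frac{d\theta_j}{dx_j}=\frac{1+u_j^2}{1-u_j^2}.
\]
In the variables $x$, Weyl's density is thus $\Delta(x)^2/(d!(2\pi)^d)$ multiplied by
\[
\prod_{i,j=1}^d\frac{1+u_iu_j}{1-u_iu_j}=\exp\Big[\sum_{k\text{ odd}}\frac2k\Big(\sum_ju_j^k\Big)^2\Big]\ge1 .
\]

The event $T\ge td$ is $|x|^2\le2d(1-t)$, and $2d(1-t)\le d$. Hence the part of this ball inside the cone $\mathcal K=\{\max_j|x_j|<2|x|/\sqrt d\}$ lies in $(-2,2)^d$. Let $\gamma_d$ be the probability of $\mathcal K$ in the ensemble of Fact \ref{fGUE}. The measure $\Delta(x)^2dx$ is homogeneous of degree $d^2$, so polar coordinates give
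\[
\Pr[T\ge td]\ge\frac1{d!(2\pi)^d}\int_{\mathcal K\cap\{|x|^2\le2d(1-t)\}}\Delta(x)^2dx
=\gamma_d\;\frac{\prod_{j=1}^{d-1}j!}{(2\pi)^{d/2}}\;\frac{(d(1-t))^{d^2/2}}{\Gamma(1+d^2/2)} .
\]
By \eqref{asym}, the right-hand side is at least $c\,\gamma_d\,d^{-13/12}e^{-d^2/4}(2-2t)^{d^2/2}=c\,\gamma_d\,d^{-13/12}e^{-d^2J(t)}$.

It remains to see that $\inf_d\gamma_d>0$. Each $\gamma_d$ is positive, since $\mathcal K$ is open and nonempty. Moreover $\mathcal K$ contains every $x$ with $|x|\ge d$ and $\max_j|x_j|<2\sqrt d$. By Fact \ref{fGUE} and the central limit theorem, $\liminf\gamma_d\ge\frac12-2(1-F_2(0))>0$.
\end{proof}

\begin{lemma}\label{lGauss}
For $0\le x\le d/2$ one has $\Pr[T\ge x]\ge d^{-C}e^{-x^2}$.
\end{lemma}

\begin{proof}
Let $\psi(x)=e^{x^2}\Pr[T\ge x]$ for $x\ge0$, so that $\psi\le1$ by \eqref{subgauss}. On $[0,d/2]$ we have $\psi\ge\Pr[T\ge d/2]>0$, so we may assume that $d$ exceeds a universal constant. We first find a point $y$ slightly to the right of $x$ where $\psi$ is not small. We then show that $\psi$ cannot grow quickly between $x$ and $y$.

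\emph{Step 1. There is $y\in[x,d/2]$ with $y-x\le5\sqrt{\ln d}$ and $\psi(y)\ge d^{-4}$.}
Let $\ell=2\sqrt{\ln d}$. If $x+2\ell+1>d/2$, then $y=d/2$ works by Lemma \ref{lFlat}. Otherwise choose an integer $s$ with $x+\ell\le s/2\le x+\ell+\frac12$, so that $2\le s\le d$. Fact \ref{fSzego} and Lemma \ref{lFlat} in dimension $s$ give
\[
Z_d(s)\ge Z_s(s)\ge e^{s^2/2}\,{\Pr}_s[T\ge s/2]\ge c\,d^{-2}e^{s^2/4}.
\]
On the other hand,
\[
Z_d(s)\le1+\int_0^\infty se^{sy}\Pr[T\ge y]\,dy=1+s\,e^{s^2/4}\int_0^\infty e^{-(y-s/2)^2}\psi(y)\,dy .
\]
The region $|y-s/2|>\ell$ contributes at most $e^{-\ell^2}=d^{-4}$ to the last integral, and $e^{-s^2/4}\le d^{-4}$. Therefore
\[
c\,d^{-2}\le d^{-4}+d^{-3}+d\sqrt\pi\max_{|y-s/2|\le\ell}\psi(y).
\]
The window $|y-s/2|\le\ell$ lies in $[x,x+2\ell+1]$, so the claim follows for large $d$.

\emph{Step 2. For $0\le x\le y\le d/2$ and $b\ge1$,}
\begin{equation}\label{growth}
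\psi(y)\le e\,d^2\,e^{b(y-x)}\big(\psi(x)+d\,e^{-b^2/2}\big).
\end{equation}
The divergence of the vector field $\sum_j\sin\theta_j\,\partial_{\theta_j}$ with respect to Weyl's density is
\[
\sum_j\cos\theta_j+\sum_{i<j}(\sin\theta_i-\sin\theta_j)\cot\frac{\theta_i-\theta_j}2=\sum_j\cos\theta_j+\sum_{i<j}(\cos\theta_i+\cos\theta_j)=d\cdot T .
\]
The derivative of $T$ along this field is $-\sum_j\sin^2\theta_j=-(d-T_2)/2$. The law of $T$ has no atoms, so integration by parts against the Lipschitz function $(T-z)_+$ gives
\[
w(z):=e^{z^2}\,\E\big[T\,(T-z)_+\big]=e^{z^2}\,\E\Big[\frac{d-T_2}{2d}\,\mathbf 1_{T\ge z}\Big].
\]
For $z\ge0$, this identity and \eqref{subgauss} imply
\[
0\le w\le\psi,\qquad w\le\frac{1+b/d}2\,\psi+e^{-b^2/2}.
\]
The second bound gives $\psi\ge2(1-b/d)w-2e^{-b^2/2}$. Differentiating the definition of $w$, we obtain on $[0,d/2]$
\[
w'(z)=2zw-e^{z^2}\E[T\,\mathbf 1_{T\ge z}]\le2zw-z\psi\le b\,w+d\,e^{-b^2/2}.
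\]
By Gr\"onwall's inequality, $w(z)\le e^{b(z-x)}(\psi(x)+d\,e^{-b^2/2})$ for $x\le z\le d/2$.

If $y\ge x+1/d$, take $z=y-1/d$. Then $\E[T(T-z)_+]\ge d^{-2}\Pr[T\ge y]$ and $y^2-z^2\le1$, so $\psi(y)\le e\,d^2w(z)$. If $y<x+1/d$, then $y^2-x^2\le1$ and $\psi(y)\le e\,\psi(x)$. Either way \eqref{growth} holds.

Finally, apply \eqref{growth} with the $y$ of Step 1 and $b=12\sqrt{\ln d}$. It reads $d^{-4}\le e\,d^{62}(\psi(x)+d^{-71})$, and so $\psi(x)\ge d^{-67}$ for large $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prTail}]
For the upper bound, multiply $M(t)(td)^{2k}\le\E|\Tr U|^{2k}$ by $(s/2)^{2k}/k!^2$ and sum over $k$. Since the Haar measure is invariant under global phases,
\begin{equation}\label{MZ}
M(t)\,I_0(std)\le\E\,I_0(s|\Tr U|)=Z_d(s).
\end{equation}
Take $s=2td$. Fact \ref{fSzego} and \eqref{I0} give, for every $0<t<1$,
\begin{equation}\label{Mgauss}
M(t)\le6\sqrt{1+2d^2}\;e^{-d^2t^2}\le9d\,e^{-d^2t^2},
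\end{equation}
which settles $t\le1/2$. For $t\ge1/2$, put $r=\sqrt{2-2t}\le1$, so that $e^{-J(t)}=e^{-1/4}r$. Take $s=d/r^2$. Then \eqref{I0} gives $I_0(std)\ge r\,e^{std}/(9d)$, and $sd(1-t)=d^2/2$. By Lemma \ref{lZ} and \eqref{MZ},
\[
M(t)\le Cd^{3/2}\,r^{d^2-1}e^{-d^2/4}\le Cd^{3/2}e^{-\nu J(t)} .
\]

For the lower bound with $t\le1/2$, use $v(t)\ge\Pr[T\ge td]$ and Lemma \ref{lGauss}, noting that $d^2t^2\le\nu J(t)+1/4$. For $t\ge1/2$, observe that $T\ge td$ forces both $|\Tr U|\ge td$ and $|\arg\Tr U|\le\arccos t\le\pi r/2$. The argument of $\Tr U$ is uniform and independent of its modulus, so $\Pr[T\ge td]\le v(t)\,r/2\le v(t)e^{-J(t)}$. Lemma \ref{lFlat} now gives $v(t)\ge c\,d^{-2}e^{-\nu J(t)}$. Constants can be absorbed in $d^{-C}$ because $d\ge2$.
\end{proof}

\subsection{Theorem \ref{thCode}}

\begin{proof}
We use the bi-invariant pseudometric
\[
\operatorname{dist}(U,W)=\frac1{\sqrt d}\min_\varphi\|U-e^{i\varphi}W\|_2=\sqrt{2-2|\Tr U^\dagger W|/d}.
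\]
Let $\beta(\rho)$ be the Haar measure of a closed ball $\ball(U,\rho)$. For $0<\rho\le1$ we have $\beta(\rho)=v(1-\rho^2/2)$, so Proposition \ref{prTail} gives
\begin{equation}\label{vol}
d^{-C}(e^{-1/4}\rho)^\nu\le\beta(\rho)\le d^{C}(e^{-1/4}\rho)^\nu .
\end{equation}
Set $\eps'=\eps/(1+d^{-2})$ and $r^2=2-2\sqrt{1-\eps'}\le2\eps'$, so that $\beta(r)=v(\sqrt{1-\eps'})$.

\emph{Step 1. Reduction to meeting half-spaces.}
For a unitary $U$ and a test $\tau$, let
\[
H_{U,\tau}=\{W\in\UU(\HH_d):\ \tau(\Ad_U-\Ad_W)\le\eps\}.
\]
Suppose that $\{W_1,\dots,W_m\}$ meets every $H_{U,\tau}$. By \eqref{tests} and the minimax theorem, used as in \cite{AKT}, every $U$ satisfies
\[
\min_p\frac12\Big\|\Ad_U-\sum_lp_l\Ad_{W_l}\Big\|_\diamond=\sup_\tau\min_l\tau(\Ad_U-\Ad_{W_l})\le\eps,
\]
where $p$ runs over probability vectors. Then $\sum_lW_l\otimes|l\ra\la l|$ defines an $\epsUPQP$.

\emph{Step 2. Each half-space contains a polynomial fraction of a ball.}
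We claim that
\begin{equation}\label{depth}
\Pr\big[H_{U,\tau}\cap\ball(U,r)\big]\ge\frac{\beta(r)}{10d^3}.
\end{equation}
Let $W$ be uniform in $\ball(\id,r)$; in the rest of this step, averages refer to this $W$. Its law is invariant under conjugation, so the Choi state of $\E\,\Ad_W$ is isotropic. Hence $\E\,\Ad_W=F\,\id+(1-F)\mathcal N$, where $\mathcal N$ is a channel and $F=\E|\Tr W|^2/d^2\ge1-\eps'$. By \eqref{tests}, the function $g(W)=\tau(\Ad_U-\Ad_{UW})$ has mean at most $\eps'$.

The law of $W$ is also invariant under inversion. The symmetrized function
\[
\tilde g(W)=\frac{g(W)+g(W^\dagger)}2=\frac12\,\tau\big(\Ad_U\circ(\id-\Ad_W)\circ(\id-\Ad_{W^\dagger})\big)
\]
therefore has the same mean. Both $\id-\Ad_W$ and $\id-\Ad_{W^\dagger}$ have diamond norm at most $2\min_\varphi\|\id-e^{i\varphi}W\|_2\le2\sqrt d\,r$, so $|\tilde g|\le2dr^2\le4d\eps'$. Markov's inequality for $\tilde g+4d\eps'\ge0$ gives
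\[
\Pr[\tilde g\le\eps]\ge\frac{\eps-\eps'}{\eps+4d\eps'}=\frac{d^{-2}}{1+d^{-2}+4d}\ge\frac1{5d^3}.
\]
If $\tilde g(W)\le\eps$, then $g(W)\le\eps$ or $g(W^\dagger)\le\eps$. These two events are equally likely, which proves \eqref{depth}.

\emph{Step 3. Localization.}
Applying Fact \ref{fNet} to the whole group would cost a factor $\ln(1/\eps)$. To avoid it, we construct closed sets $\mathcal A_1,\dots,\mathcal A_L$ of measure at least $\beta(r)$ such that
\begin{equation}\label{cover}
\text{each }\ball(U,r)\text{ lies in some }\mathcal A_i,\qquad\sum_i\Pr[\mathcal A_i]\le d^C,\qquad\ln\frac{\Pr[\mathcal A_i]}{\beta(r)}\le d^C .
\end{equation}
If $(\nu+2)r>1$, the whole group alone will do, by \eqref{vol} with $\rho=1/(\nu+2)$.

Otherwise we follow Rogers \cite{Rogers}. Let $\mathcal S$ be a maximal set with pairwise distances larger than $r$. Then $|\mathcal S|\le1/\beta(r/2)$, and every unitary is within $r$ of $\mathcal S$. Put $\Lambda=\ln[\beta(\nu r)/\beta(r/2)]$, which is at most $d^C$ by \eqref{vol}. Draw $\lceil\Lambda/\beta(\nu r)\rceil$ independent Haar random centers. The expected number of points of $\mathcal S$ farther than $\nu r$ from all of them is at most $|\mathcal S|e^{-\Lambda}\le1/\beta(\nu r)$. Fix an outcome with at most this many such points, and add them to the centers.

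There are now $L\le(\Lambda+2)/\beta(\nu r)$ centers, and every unitary is within $(\nu+1)r$ of one of them. Let the $\mathcal A_i$ be the balls of radius $(\nu+2)r$ around the centers. By \eqref{vol}, $\Pr[\mathcal A_i]\le d^C(1+2/\nu)^\nu\beta(\nu r)$ and $\Pr[\mathcal A_i]\le d^C(\nu+2)^\nu\beta(r)$. This gives \eqref{cover}.

\emph{Step 4. The list of unitaries.}
The map $W\mapsto\Ad_W$ takes values in a real vector space of dimension $d^4$, and each $H_{U,\tau}$ is the preimage of a closed half-space. For each $i$, apply Fact \ref{fNet} to the image of the uniform measure on $\mathcal A_i$, with $\eta_i=\beta(r)/(10d^3\Pr[\mathcal A_i])$. By \eqref{depth} and \eqref{cover}, the union of the resulting lists meets every $H_{U,\tau}$. Its size is
\[
m\le\sum_iCd^4\,\eta_i^{-1}\ln(1/\eta_i)\le\frac{d^C}{v(\sqrt{1-\eps'})} .
\]

It remains to replace $\eps'$ by $\eps$. With $t=\sqrt{1-\eps}$, the quantity $-\eps R'(\eps)$ equals $\eps$ for $\eps\ge3/4$ and $(1+t)/(4t)$ for $\eps\le3/4$. It never exceeds one, so $\nu[R(\eps')-R(\eps)]\le\nu\ln(1+d^{-2})\le1$. Proposition \ref{prTail} then gives $v(\sqrt{1-\eps'})\ge d^{-C}v(\sqrt{1-\eps})$.
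\end{proof}

\subsection{Theorem \ref{thMain} and Corollary \ref{cor}}

\begin{proof}
Theorems \ref{thComp} and \ref{thCode} and Proposition \ref{prTail} give the chain \eqref{chain}, which is Theorem \ref{thMain}. The statement about mixed programs and average fidelity holds because \eqref{moments} was derived under those weaker assumptions.

Theorem \ref{thComp} and \eqref{Mgauss} give $9dm\ge e^{(1-\eps)d^2}$, the first claim of the corollary. For the second, let $C$ be the exponent in Theorem \ref{thMain}, let $d^{2C}\le m\le e^{d^2}$, and set $1-\eps=(\ln m)/(4d^2)\le1/4$. Then $m(d,\eps)\le d^Cm^{1/4}\le m$, so this value of $1-\eps$ is achievable.
\end{proof}

\begin{observation}
Since \eqref{comp} was proved for all closed subgroups, it also constrains processors for restricted groups of gates. For the diagonal matrices with entries $\pm1$, the bound $\log_2m\ge\frac{1-\eps}{12}d-\frac23\log_2d$ was noted in \cite{KPP}. For this group, multiplying \eqref{moments} by $s^{2k}/(2k)!$ and summing gives $\cosh(std)\le m\,(\cosh s)^d$, with $t=\sqrt{1-\eps}$. The choice $\tanh s=t$ yields
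\[
\log_2m\ge\Big[1-h\Big(\frac{1-\sqrt{1-\eps}}2\Big)\Big]d-1,
\]
where $h$ is the binary entropy in bits. As $\eps\to0$ the bound on $m$ tends to $2^{d-1}$, the number of distinct channels in the family.
\end{observation}

\end{document}
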